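# Polynomial methods are communication-optimal for principal component projection and linear systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rows of a matrix with $d$ columns are split between two parties with unlimited computing power. We prove that every randomized interactive protocol with error and failure probability $\varepsilon$ needs $\Omega(d\min\{d,\mathcal K\log(1/\varepsilon)\})$ bits. Here $\mathcal K=\sqrt\kappa$ for linear systems, $\mathcal K=1/\sqrt{\text{gap}}$ for the top eigenvector, and $\mathcal K=\sqrt\kappa/\gamma$ for principal component projection and regression. Up to logarithmic factors, it is therefore optimal either to run Chebyshev iteration or to send the whole matrix. We also determine the round complexity of applying any matrix function: with $o(d^2/R^3)$ bits, $R$ messages are asymptotically no more powerful than polynomials of degree $R$. These results answer questions of Alistarh and Korhonen and of Arjevani and Shamir.

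## 1. Introduction

Polynomial methods for principal component projection (PCP) and regression (PCR) need degree proportional to the inverse eigengap $1/\gamma$ [FMMS16, AL17]. Jin and Sidford [JS19] sidestep polynomials by using rational approximation and sampling individual rows. Yet $1/\gamma$ reappears in their running time, much as $\sqrt\kappa$ persists in iterative linear solvers.

Are these factors intrinsic? Matrix–vector lower bounds do not settle this, because algorithms that read rows lie outside that model. We answer the question for communication, with no assumption on the form of the algorithm.

### 1.1 Model

The rows of a real matrix $A$ with $d$ columns are divided between Alice and Bob. Thus $M=A^{\mathsf T}A=M_A+M_B$, and each party knows one summand. We assume $M\preceq I$. A unit vector $v$ is public.

Protocols may use shared randomness and arbitrary measurable local computation. Alice gives the output. A protocol *uses $C$ bits* if, for each value of the coins, it has at most $2^C$ transcripts.

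| Problem | Promise | Target | $\mathcal K$ |
|---|---|---|---|
| LS | $M\succeq I/\kappa$ | $(\kappa M)^{-1}v$ | $\sqrt\kappa$ |
| EIG | $\lambda_1=1$, $\lambda_2\le1-\gamma$ | unit top eigenvector, up to sign | $1/\sqrt\gamma$ |
| PCP | no eigenvalue in $((1-\gamma)\lambda,(1+\gamma)\lambda)$ | $Pv$ | $\sqrt\kappa/\gamma$ |
| PCR | as for PCP | $x^*=PA^+y$, for a public unit vector $y$ | $\sqrt\kappa/\gamma$ |

In the last two rows, $\lambda=1/\kappa\le1/2$, $\gamma\le1/4$, and $P$ projects onto the eigenvectors of $M$ with eigenvalue above $\lambda$.

For the first three problems, *accuracy $\varepsilon$* means Euclidean error at most $\varepsilon$. For LS this is implied by relative error $\varepsilon$ in either the Euclidean or the energy norm. For PCR it means, as in [JS19],
$$\|(I-P)x\|\le\varepsilon,\qquad \|Ax-y\|\le\|Ax^*-y\|+\varepsilon .$$

### 1.2 Previous results

**Matrix–vector queries.** Krylov methods are essentially optimal for eigenvectors and regression [SER18, BHSW20]. Dereziński, Epperly and Meyer [DEM26] obtained the optimal joint dependence on condition number and accuracy for linear systems; see also [Sha26].

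**Bits.** Tsitsiklis and Luo [TL87] proved an $\Omega(d\log(1/\varepsilon))$ bound for quadratic minimization. Alistarh and Korhonen [AK20] extended it to many machines and left the dependence on $\kappa$ open. Bounds of $\Omega(d^2)$ are known for exact solution with unrestricted conditioning [VWW20] (see also [GLP+24]), and for approximate solution by one-way protocols [DKS19]. To my knowledge, no bound polynomial in $\kappa$ or $1/\gamma$ was known for general interactive protocols.

**Rounds.** Arjevani and Shamir [AS15] proved that $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds are needed under a linear-span assumption. Without that assumption they handled one round, and they posed the multi-round case as an open problem.

### 1.3 New results

**Theorem 1 (bits).** There are absolute constants $c,\varepsilon_0>0$ and $d_0$ with the following property. Let $d\ge d_0$, $\mathcal K\ge2400$ and $\varepsilon\le\varepsilon_0$. For each of the four problems, every protocol that achieves accuracy $\varepsilon$ with probability $1-\varepsilon$ uses at least
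$$c\,d\,\min\{d,\ \mathcal K\log(1/\varepsilon)\}$$
bits, however many rounds it has. With success probability $2/3$, it uses at least $c\,d\min\{d,\mathcal K\}$ bits.

Conversely, $O(d\ell\min\{d,\mathcal K\ell\})$ bits suffice, where $\ell=\log(d\mathcal K/\varepsilon)$. For LS, $O(d\sqrt\kappa\log\kappa\log(1/\varepsilon))$ bits also suffice (Section 6).

For a compact set $\Sigma\subset[0,1]$ and a continuous $f:\Sigma\to\mathbb R$, put
$$E_R(f)=\min_{\deg p\le R}\ \max_\Sigma|f-p| .$$

**Theorem 2 (rounds).** Let $n=\lfloor d/(R+2)\rfloor\ge4$. There is a distribution of inputs with $\operatorname{spec}M\subset\Sigma$ on which the output $\hat x$ of every protocol with $R$ messages and $C$ bits satisfies
$$\|\hat x-f(M)v\|\ge(1-Z)\,E_R(f),\qquad\text{where } Z\ge0,\quad \mathbb EZ\le\frac1{\sqrt n}+\frac{5\sqrt{(R+1)C}}{n}.$$

So if $C=o(d^2/R^3)$, the error is at least $(1-o(1))E_R(f)$ with probability $1-o(1)$. Conversely, for fixed $f$, $R$ and $\zeta>0$, error $E_R(f)+\zeta$ is achievable with $R$ messages of $O(d)$ bits.

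A *row-action algorithm with precision $w\ge1$* stores vectors in $\mathbb R^d$ of norm at most $2^w$, initially the rows of $A$. It may introduce explicit vectors and form linear combinations for free. It learns about $A$ only through inner products of stored vectors, returned with additive error at most $2^{-w}$. It outputs a stored vector. Conjugate gradients, Kaczmarz, SVRG and the algorithm of [JS19] are built from these operations.

**Corollary 3.** Under the hypotheses of Theorem 1:

1. For LS and PCP, a protocol with $R$ messages, $o(d^2/R^3)$ bits and constant success probability has $R=\Omega(\mathcal K\log(1/\varepsilon))$.
2. For an algorithm making $p$ passes over the rows with $S$ bits of memory, the lower bounds of Theorem 1 apply to $2pS$. For LS and PCP, $S=o(d^2/p^4)$ forces $p=\Omega(\mathcal K\log(1/\varepsilon))$.
3. For LS, PCP and PCR, a row-action algorithm with success probability $2/3$ needs $\Omega(d\min\{d,\mathcal K\}/w)$ inner products.

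On dense square matrices with $\kappa=O(1)$, the algorithm of [JS19] uses $\tilde O(d/\gamma)$ row operations. Part 3 matches this for $\gamma\ge1/d$ at polylogarithmic precision.

These are not running-time bounds for general RAM algorithms. I do not know whether the factor $\log(1/\varepsilon)$ in Theorem 1 persists at success probability $2/3$.

### 1.4 Method

Alice and Bob hold Haar unitaries $U$ and $V$. We split the vector $(VU)^tb$ into pieces indexed by hook-shaped representations. About half of its mass lies in pieces that are antisymmetric in at least $t/2$ indices. We show that such pieces are invisible to protocols with $o(dt)$ bits.

Bounding rectangles through high moments is a familiar strategy [KR11], and hypercontractivity on compact groups is developed in [EKLM24]. The new ingredient is Proposition 4, in which antisymmetry gains a factor of $t$ in the usable moment order.

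Theorem 2 combines the split tridiagonal construction of [AS15], extremal Jacobi matrices as in [MS24], and a continuous form of pointer chasing [NW93], which we analyze by optimal transport.

We write $\|X\|_{L^p}=(\mathbb E\|X\|^p)^{1/p}$.

## 2. A moment inequality on the unitary group

Let $U$ be a Haar unitary of size $n$. For $0\le k\le n$ and $l\ge0$, let $\rho_{k,l}(Z)$ be the restriction of $Z^{\otimes(k+l)}$ to $\Lambda^k\mathbb C^n\otimes\operatorname{Sym}^l\mathbb C^n$.

**Proposition 4.** For every integer $1\le m\le n$ and every operator $\Gamma$,
$$\big\|\operatorname{tr}(\Gamma\rho_{k,l}(U))\big\|_{L^{2m}}^2\le\Theta_{k,l}\|\Gamma\|_F^2,\qquad \Theta_{k,l}=(2e)^{k+l}\Big(\frac{e(k+m)}n\Big)^k .$$

Ordinary hypercontractivity would put $km$ in place of $k+m$. We begin with a Gaussian version.

**Lemma 5.** If $G$ has independent standard complex Gaussian entries, then
$$\|\operatorname{tr}(\Gamma\,\Lambda^kG)\|_{L^{2m}}^2\le(k+m)^k\|\Gamma\|_F^2 .$$

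*Proof.* For a vector $a$, a linear map $L$ and a standard complex Gaussian vector $g$,
$$\|a+Lg\|_{L^{2m}}^2\le\|a\|^2+\|L\|_F^2+(m-1)\|L\|^2. \tag{1}$$
To see this, put $y=a+\sqrt s\,Lg$ and $\varphi(s)=\mathbb E\|y\|^{2m}$. The heat equation and Hölder's inequality give
$$\varphi'=m\,\mathbb E\big[\|y\|^{2m-2}\|L\|_F^2+(m-1)\|y\|^{2m-4}\|L^*y\|^2\big]\le m\big(\|L\|_F^2+(m-1)\|L\|^2\big)\varphi^{1-1/m}.$$
Integrating $(\varphi^{1/m})'$ over $[0,1]$ proves (1).

Now let $g_1,\dots,g_N$ be independent standard complex Gaussian vectors. Consider
$$F=\sum_{I\subset[N],\ |I|\le k}\omega_I\big((g_i)_{i\in I}\big),$$
where $\omega_I$ is an alternating $|I|$-linear form. Let $\|\omega_I\|$ be the Euclidean norm of its values on increasing tuples of basis vectors. We claim that
$$\|F\|_{L^{2m}}^2\le\sum_I(k+m)^{|I|}\|\omega_I\|^2 .$$
This implies the lemma on taking the $g_i$ to be the columns of $G$.

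We induct on $N$, the case $N=0$ being trivial. Let $\iota_u$ denote insertion of $u$ as the first argument. For an alternating $j$-form $\omega$,
$$\|\iota_u\omega\|\le\|u\|\,\|\omega\|,\qquad \sum_i\|\iota_{e_i}\omega\|^2=j\|\omega\|^2. \tag{2}$$
Conditioning on $g_1$ and applying the induction hypothesis gives
$$\mathbb E\big[|F|^{2m}\mid g_1\big]\le\Big(\sum_{I\not\ni1}(k+m)^{|I|}\|\omega_I+\iota_{g_1}\omega_{I\cup\{1\}}\|^2\Big)^m=\|a+Lg_1\|^{2m}.$$
Here $a=(\omega_I)_{I\not\ni1}$ and $Lg=(\iota_g\omega_{I\cup\{1\}})_{I\not\ni1}$, in the weighted direct sum.

Put $Q=\sum_{I\not\ni1}(k+m)^{|I|}\|\omega_{I\cup\{1\}}\|^2$. By (2), $\|L\|^2\le Q$ and $\|L\|_F^2\le kQ$. So (1) gives $\|F\|_{L^{2m}}^2\le\|a\|^2+(k+m)Q$, which is the claim. ∎

*Proof of Proposition 4.* We compare a family of norms studied by Faraut and Korányi [FK90], using standard identities from [Mac95].

For a partition $\mu$ with at most $n$ rows, let $\pi_\mu$ be the corresponding irreducible polynomial representation, in a basis making it unitary on $\mathrm U(n)$. Let $s_\mu=\operatorname{tr}\pi_\mu$, let $H_\mu$ be the product of the hook lengths, and put $(N)_\mu=\prod_{(i,j)\in\mu}(N+j-i)$. Then
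$$\dim\pi_\mu=\frac{(n)_\mu}{H_\mu},\qquad \det(I-Z)^{-N}=\sum_\mu\frac{(N)_\mu}{H_\mu}s_\mu(Z),\qquad e^{\operatorname{tr}Z}=\sum_\mu\frac{s_\mu(Z)}{H_\mu}.$$

Every polynomial in the entries of $Z$ has a unique expansion $F=\sum_\mu\operatorname{tr}(F_\mu\pi_\mu(Z))$. For an integer $N\ge1$ define
$$\|F\|_{(N)}^2=\sum_\mu\frac{H_\mu}{(N)_\mu}\|F_\mu\|_F^2,$$
where $F_\mu$ is required to vanish whenever $(N)_\mu=0$. We use three facts.

- By Schur orthogonality, $\|F\|_{(n)}^2=\mathbb E|F(U)|^2$.
- We have $\mathbb E|F(G)|^2=\sum_\mu H_\mu\|F_\mu\|_F^2$, since both norms have reproducing kernel $e^{\operatorname{tr}ZY^*}$.
- The norm $\|\cdot\|_{(N)}$ has reproducing kernel $\det(I-ZY^*)^{-N}$ on the open operator-norm unit ball. By the product theorem for kernels [Aro50], the restriction $F(Z,Z')\mapsto F(Z,Z)$ is a contraction from the tensor product of the spaces $(N)$ and $(N')$ into the space $(N+N')$.

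For $h\le n$ we have $\prod_{i\le h}(n+1-i)\ge(n!)^{h/n}\ge(n/e)^h$. Also $\frac{2n+j-i}{n+j-i}\le\frac{2n}{n+1-i}$. Applying these to each column of $\mu$ gives
$$(n)_\mu\ge(n/e)^{|\mu|},\qquad (2n)_\mu\le(2e)^{|\mu|}(n)_\mu. \tag{3}$$

*Exterior powers.* Let $F=\operatorname{tr}(\Gamma\Lambda^kZ)$. The polynomial $F^m$ is homogeneous of degree $km$, so (3) gives $\mathbb E|F(U)|^{2m}\le(e/n)^{km}\,\mathbb E|F(G)|^{2m}$. By Lemma 5,
$$\|\operatorname{tr}(\Gamma\Lambda^kU)\|_{L^{2m}}^2\le\big(e(k+m)/n\big)^k\|\Gamma\|_F^2. \tag{4}$$

*Symmetric powers.* Let $F=\operatorname{tr}(\Gamma\operatorname{Sym}^lZ)$. Then $\|F\|_{(1)}=\|\Gamma\|_F$, so the product theorem gives $\|F^n\|_{(n)}\le\|\Gamma\|_F^n$. Since $m\le n$,
$$\|\operatorname{tr}(\Gamma\operatorname{Sym}^lU)\|_{L^{2m}}\le\|\Gamma\|_F. \tag{5}$$

*Both together.* Let $F(Z,Z')=\operatorname{tr}(\Gamma(\Lambda^kZ\otimes\operatorname{Sym}^lZ'))$, and let $U'$ be an independent copy of $U$. Write $F(U,U')=\operatorname{tr}(\Gamma(U')\Lambda^kU)$. The entries of $\Gamma(U')$ are $\operatorname{tr}(\Gamma_{IJ}\operatorname{Sym}^lU')$, where the $\Gamma_{IJ}$ are the blocks of $\Gamma$. By (4), the triangle inequality in $L^m$, and (5),
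$$\|F(U,U')\|_{L^{2m}}^2\le\Big(\frac{e(k+m)}n\Big)^k\sum_{I,J}\|\Gamma(U')_{IJ}\|_{L^{2m}}^2\le\Big(\frac{e(k+m)}n\Big)^k\|\Gamma\|_F^2 .$$
Finally, by (3) and the product theorem,
$$\mathbb E|F(U,U)|^{2m}\le(2e)^{m(k+l)}\|F(Z,Z)^m\|_{(2n)}^2\le(2e)^{m(k+l)}\,\mathbb E|F(U,U')|^{2m}.$$
Combining the last two displays completes the proof. ∎

## 3. Each degree costs $\Omega(n)$ bits

Alice holds $U$ and Bob holds $V$, independent Haar unitaries of size $n$. Fix a unit vector $b\in\mathbb C^n$, and put
$$W=VU,\qquad m=\lfloor10^{-6}n\rfloor .$$
The law of $W$ is invariant under multiplication by a unit scalar. Hence functions of different degrees of homogeneity are orthogonal. In particular, the vectors $W^tb$, $t\in\mathbb Z$, are orthonormal in $L^2$.

**Theorem 6.** Let $g$ be continuous on the unit circle, with Fourier coefficients $\hat g_t$ and $\|g\|_2^2=\sum_t|\hat g_t|^2$. Let $1\le T\le m$ be an integer. If a protocol uses $C\le2mT$ bits, then Alice's output $\hat x$ satisfies
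$$\|\hat x-g(W)b\|_{L^2}\ge\frac23\Big(\sum_{t=T}^m|\hat g_t|^2\Big)^{1/2}-2\cdot4^{-T}\|g\|_2 .$$

It suffices to prove this for each value of the coins. So assume the protocol is deterministic, with transcript $\Pi$.

Say that a $\mathbb C^n$-valued function of $W$ has *type $(k,l)$* if its coordinates are $\operatorname{tr}(\Gamma_i\rho_{k,l}(W))$ for operators with $\sum_i\Gamma_i^*\Gamma_i\preceq I$.

**Lemma 7.** If $\psi$ has type $(k,l)$, then $\|\mathbb E[\psi\mid U,\Pi]\|_{L^2}\le2^{C/(2m)}\Theta_{k,l}$.

*Proof.* Drop the subscripts $k,l$. A transcript corresponds to a rectangle $\mathcal A\times\mathcal B$. Let its sides have measures $\alpha,\beta>0$, and put $\bar V=\mathbb E[\rho(V)\mid V\in\mathcal B]$.

Apply Hölder's inequality and Proposition 4 to $\operatorname{tr}(\bar V^*\rho(V))$. This gives $\|\bar V\|_F^2\le\beta^{-1/m}\Theta$.

On the rectangle, the coordinates of $\mathbb E[\psi\mid U,\Pi]$ are $\operatorname{tr}(\Gamma_i\bar V\rho(U))$. The same two inequalities give
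$$\sum_i\mathbb E\big[|\operatorname{tr}(\Gamma_i\bar V\rho(U))|^2\,\big|\,U\in\mathcal A\big]\le\alpha^{-1/m}\Theta\sum_i\|\Gamma_i\bar V\|_F^2\le(\alpha\beta)^{-1/m}\Theta^2 .$$
Now average over the at most $2^C$ rectangles. Their measures sum to $1$, so $\sum(\alpha\beta)^{1-1/m}\le2^{C/m}$. ∎

**Lemma 8.** For $1\le t\le m$ there is a $\mathbb C^n$-valued polynomial $\psi_t(W)$, homogeneous of degree $t$, such that:

1. $\mathbb E\langle\psi_t,W^tb\rangle=\|\psi_t\|_{L^2}^2\ge4/9$;
2. $(t+1)\psi_t$ is a sum of at most $(t+1)^3$ functions, each of type $(k,t-k)$ for some $k\ge t/2$.

*Proof.* Let $\chi_j=s_{(t+1-j,1^j)}$, $0\le j\le t$, be the hook characters. The Murnaghan–Nakayama and Pieri rules [Mac95] give
$$\operatorname{tr}W^{t+1}=\sum_{j=0}^t(-1)^j\chi_j,\qquad \chi_j=\sum_{k=j+1}^{t+1}(-1)^{k-j-1}\operatorname{tr}\rho_{k,t+1-k}. \tag{6}$$
For a polynomial $\phi$, define the matrix $\nabla\phi$ by $\frac d{ds}\phi(W+sH)|_{s=0}=\operatorname{tr}(\nabla\phi(W)H)$. Differentiating the first identity gives
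$$W^tb=\frac1{t+1}\sum_{j=0}^t(-1)^j\,\nabla\chi_j\,b .$$
Let $\psi_t$ be the part of this sum with $j\ge t/2$.

*Part 1.* By conjugation invariance, $\mathbb E[(\nabla s_\mu)^*\nabla s_\nu]$ is a scalar matrix. Therefore
$$\mathbb E\langle\nabla s_\mu\,b,\nabla s_\nu\,b\rangle=\tfrac1n\,\mathbb E\langle\nabla s_\mu\,W,\ \nabla s_\nu\,W\rangle_F .$$
The entries of $\nabla s_\mu(W)W$ are $\operatorname{tr}(\pi_\mu(W)\,d\pi_\mu(e_ie_j^*))$. By Schur orthogonality, the last expectation vanishes for $\mu\ne\nu$. For $\mu=\nu$ it equals
$$\frac1{\dim\pi_\mu}\sum_{i,j}\|d\pi_\mu(e_ie_j^*)\|_F^2=n|\mu|+2\sum_{(i,j)\in\mu}(j-i),$$
the eigenvalue of the quadratic Casimir operator.

So the vectors $\nabla\chi_j\,b$ are orthogonal in $L^2$, with squared norms $(t+1)(1+(t-2j)/n)$. At least half of the indices satisfy $j\ge t/2$. Hence
$$\mathbb E\langle\psi_t,W^tb\rangle=\|\psi_t\|_{L^2}^2\ge\tfrac12(1-t/n)\ge\tfrac49 .$$

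*Part 2.* Let $k+l=t+1$, and let $Q$ be the orthogonal projection onto $\Lambda^k\otimes\operatorname{Sym}^l$. Then $\operatorname{tr}\rho_{k,l}(W)=\operatorname{tr}(QW^{\otimes(t+1)})$.

Let $J_{a,u}$ insert the vector $u$ at position $a$ of a $t$-tensor. Differentiating in the direction $be_i^*$ gives
$$\big((\nabla\operatorname{tr}\rho_{k,l})\,b\big)_i=\sum_{a=1}^{t+1}\operatorname{tr}(\Gamma_{a,i}W^{\otimes t}),\qquad \Gamma_{a,i}=J_{a,e_i}^*QJ_{a,b}.$$
Since $\sum_iJ_{a,e_i}J_{a,e_i}^*=I$, we have $\sum_i\Gamma_{a,i}^*\Gamma_{a,i}=J_{a,b}^*QJ_{a,b}\preceq I$.

The ranges of $\Gamma_{a,i}$ and its adjoint lie in $\Lambda^{k-1}\otimes\operatorname{Sym}^l$ if $a\le k$, and in $\Lambda^k\otimes\operatorname{Sym}^{l-1}$ otherwise. Thus each of the $t+1$ summands has type $(k-1,l)$ or $(k,l-1)$. In the second identity of (6), only indices with $k-1\ge j\ge t/2$ occur. This proves part 2. ∎

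*Proof of Theorem 6.* Let $T\le t\le m$. For $k\le t$ we have $e(k+m)/n\le2e\cdot10^{-6}$. Lemmas 7 and 8, together with $(t+1)^2\le4^t$, give
$$\|\mathbb E[\psi_t\mid U,\Pi]\|_{L^2}\le(t+1)^2\,2^t\,(2e)^t\,(2e\cdot10^{-6})^{t/2}\le4^{-t}.$$
Put $x=g(W)b$. Alice's best estimate is $\bar x=\mathbb E[x\mid U,\Pi]$, and $\|\bar x\|_{L^2}\le\|g\|_2$. The functions $\phi_t=\psi_t/\|\psi_t\|_{L^2}$ are orthonormal, and
$$|\mathbb E\langle\phi_t,x\rangle|\ge\tfrac23|\hat g_t|,\qquad |\mathbb E\langle\phi_t,\bar x\rangle|\le\tfrac32\,4^{-t}\|g\|_2 .$$
Apply Bessel's inequality to $x-\bar x$, and then the triangle inequality in $\ell^2$. ∎

Theorem 6 gives a converse to Chebyshev approximation for every matrix function. From now on we identify $\mathbb C^n$ with $\mathbb R^{2n}$.

**Corollary 9.** Let $d=4n$, and let $f$ be real and continuous on $[0,1]$. Let $a_k$ be the Fourier coefficients of $f(\cos^2(\phi/2))$. Suppose $1\le T\le m$. Every protocol for $f(M)v$ with at most $2mT$ bits has worst-case root-mean-square error at least
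$$\frac23\Big(\sum_{k=2T}^{2m+1}|a_k|^2\Big)^{1/2}-2\cdot4^{-T}\|f\|_\infty .$$

*Proof.* Take $S=\begin{pmatrix}0&V\\U&0\end{pmatrix}$, $A=(I+S)/2$ and $v=(b,0)$. Then
$$f(M)v=\sum_ka_kS^kv=\Big(\sum_ta_{2t}W^tb,\ \ U\sum_ta_{2t+1}W^tb\Big).$$
Alice can remove the factor $U$ from the second block. Apply Theorem 6 to each block and combine the two bounds by the triangle inequality in $\mathbb R^2$. ∎

## 4. Proof of Theorem 1

### 4.1 The resolvent

Let $K\ge10$, $r=1-1/K$ and $q=r^2$. Put
$$\xi=\sqrt{1-q^2}\,(I-qW)^{-1}b,$$
so that $\mathbb E\|\xi\|^2=1$.

**Proposition 10.** Let $L\ge14$, $KL\le m$ and $\delta=e^{-L}$. If Alice outputs $\hat\xi$ with $\Pr[\|\hat\xi-\xi\|>\delta]\le\delta$, then the protocol uses more than $mKL/20$ bits.

*Proof.* We first convert the guarantee into a mean-square bound. The Poisson kernel expansion gives
$$\|\xi\|^2=\sum_{t\in\mathbb Z}q^{|t|}\,b^*W^tb,$$
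and the terms are orthogonal. For $t\ne0$, conjugation invariance and the standard identity $\mathbb E|\operatorname{tr}W^t|^2=\min\{|t|,n\}$ give
$$\mathbb E|b^*W^tb|^2=\frac{n+\mathbb E|\operatorname{tr}W^t|^2}{n(n+1)}\le\frac2n .$$
Hence $\mathbb E\|\xi\|^4\le1+4K/n\le2$.

Project $\hat\xi$ onto the ball of radius $\delta^{-1/4}$. Outside an event of probability at most $3\delta$, the vector $\xi$ lies in this ball and the error is at most $\delta$. By Cauchy–Schwarz, the projected estimate has mean-square error at most
$$\delta^2+2\delta^{-1/2}\cdot3\delta+2\sqrt{2\cdot3\delta}\le12\sqrt\delta. \tag{7}$$

Now take $T=\lceil KL/40\rceil\ge4$ and suppose $C\le2mT$. Since $e^{-2.2/K}\le q\le e^{-2/K}$ and $m+1-T\ge K$, we have
$$q^T\ge0.8\,\delta^{1/16},\qquad q^{2(m+1-T)}\le e^{-4},\qquad 2\cdot4^{-T}\le0.02\,q^T .$$
Apply Theorem 6 to $g(z)=\sqrt{1-q^2}/(1-qz)$. The root-mean-square error is at least
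$$\Big(\tfrac23\sqrt{1-e^{-4}}-0.02\Big)q^T\ge\tfrac12\,\delta^{1/16}.$$
This contradicts (7), because $\delta\le e^{-14}$. ∎

### 4.2 Reductions

Set
$$n=\Big\lfloor\frac{d-1}8\Big\rfloor,\qquad K=\min\Big\{\frac{\mathcal K}{240},\frac m{14}\Big\},\qquad L=\min\Big\{\frac14\ln\frac1\varepsilon,\frac mK\Big\},\qquad\theta=\varepsilon^{1/6}.$$
For suitable $d_0$ and $\varepsilon_0$, we have $K\ge10$, $L\ge14$ and $KL\le m$. Moreover $KL=\Omega(\min\{d,\mathcal K\log(1/\varepsilon)\})$.

Define a real-linear map $B:\mathbb C^n\times\mathbb C^n\times\mathbb R\to\mathbb C^n\times\mathbb C^n$ by
$$B(x_1,x_2,s)=\big(x_1-rVx_2-s\theta\sqrt{1-q^2}\,b,\ \ x_2-rUx_1\big).$$
Bob knows the first block of rows and Alice knows the second.

Deleting the last column leaves $B_0=I-rS$, with $S$ the unitary of Corollary 9. Hence $B$ has full row rank and its singular values lie in $[1/K,3]$. Its kernel is spanned by
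$$z=(\theta\xi,\ \theta rU\xi,\ 1).$$
By Markov's inequality, $\|z\|\le2$ except with probability $\theta^2$. Let $u$ be the last standard basis vector.

**Claim.** Suppose $\|z\|\le2$. For each of the four problems, at most two successful calls with accuracy $\varepsilon$ give Alice a vector within $10\sqrt\varepsilon$ of $\alpha z$, for some real $\alpha$ with $|\alpha|\ge1/9$.

In each case we pad to dimension $d$ with a public diagonal block, which is zero for EIG and the identity otherwise.

*LS.* Let $A_0$ be $B$ with the row $u^{\mathsf T}/K$ appended. Then $\|A_0\|\le4$. Also $A_0^{-1}(h,s)=(B_0^{-1}h,0)+sKz$, so $\|A_0^{-1}\|\le3K$. Thus $A=3K\kappa^{-1/2}A_0$ satisfies the promise. Since $Mz=9u/\kappa$, the target for $v=u$ is $z/9$.

*EIG.* Let $B_A$ and $B_B$ be the two row blocks of $B$. Alice takes the rows of $(I/2-B_A^{\mathsf T}B_A/18)^{1/2}$, and Bob does likewise with $B_B$. Then $M=I-B^{\mathsf T}B/18$. It has $\lambda_1=1$ and $\lambda_2\le1-1/(18K^2)\le1-\gamma$. Its top eigenvector is $\pm z/\|z\|$.

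*PCP.* Put $\tau=8\gamma K\le\sqrt\kappa/30$, and define
$$X=\begin{pmatrix}I&0\\\tau B&I\end{pmatrix},\qquad A_\pm=a_\pm X,\qquad a_\pm=\sqrt{(1\pm2\gamma)\lambda}.$$
Then $\|A_\pm\|\le\sqrt{1.5/\kappa}\,(1+3\tau)\le1$.

The vector $(z,0)$ is fixed by both $X$ and $X^{\mathsf T}$. Each singular value $s$ of $B$ contributes singular values $\sigma$ and $1/\sigma$ to $X$, where $\sigma-1/\sigma=\tau s$. Thus
$$\sigma^2\ge1+\tau s\ge1+8\gamma\ge\frac{1+2\gamma}{1-2\gamma}.$$
So both $A_+$ and $A_-$ satisfy the promise. Their projections $P_+$ and $P_-$ differ exactly by the projection onto $(z,0)$. For $v=(u,0)$ we get
$$P_+v-P_-v=(z,0)/\|z\|^2 .$$

*PCR.* The guarantee implies $\|APx-y\|\le\|Ax^*-y\|+2\varepsilon$. By Pythagoras and $\|Ax^*-y\|\le1$, this gives $\|A(Px-x^*)\|^2\le8\varepsilon$. Therefore
$$\sqrt\lambda\,\|x-x^*\|\le\sqrt{8\varepsilon}+\varepsilon\le4\sqrt\varepsilon .$$
Use $A_\pm$ with $y=(u,0)$. The targets satisfy
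$$a_+x_+^*-a_-x_-^*=(P_+-P_-)X^{-1}y=(z,0)/\|z\|^2 .$$
Alice obtains this vector with error at most $2\sqrt{1.5}\cdot4\sqrt\varepsilon\le10\sqrt\varepsilon$. This proves the claim.

**Conclusion.** Alice divides her estimate of $\alpha z$ by its last coordinate. This gives $z$ with error at most
$$\frac{3\cdot10\sqrt\varepsilon}{1/9-10\sqrt\varepsilon}\le540\sqrt\varepsilon .$$
She therefore knows $\xi$ with error at most $540\,\varepsilon^{1/3}$, except with probability $2\varepsilon+\varepsilon^{1/3}$. For small $\varepsilon_0$, both numbers are at most $\varepsilon^{1/4}\le e^{-L}$. Proposition 10 gives $2C>mKL/20$, which is the first assertion of Theorem 1.

For success probability $2/3$, run the reduction with $\varepsilon=\varepsilon_0$. A successful call lands within a known radius $\varrho$ of a fixed target, up to sign for EIG. Repeat each call a constant number of times, and select an output within $2\varrho$ of more than half of the outputs. This reduces the failure probability to $\varepsilon_0$ and at most triples the error. The same conclusion follows once $\varepsilon_0$ is small enough. ∎

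## 5. Proof of Theorem 2

By dropping a useless last message and adding empty ones, we may assume that the $R$ messages alternate and that Bob sends message $R$. The theorem also covers $R$ rounds of simultaneous messages, since these can be simulated by $R$ alternating messages. Add an empty message $R+1$ from Alice to Bob.

### 5.1 Chasing a vector

Let $U_1,\dots,U_{R+1}$ be independent Haar matrices in $\mathrm{SO}(n)$. Give $U_t$ to the *receiver* of message $t$. Fix a unit vector $b\in\mathbb R^n$, and put $x_t=U_t\cdots U_1b$.

**Lemma 11.** For every deterministic $C$-bit protocol there is a uniform unit vector $y$, independent of Alice's input and the transcript jointly, such that
$$\|x_{R+1}-y\|_{L^2}\le5\sqrt{(R+1)C}/n .$$

*Proof.* In the Hilbert–Schmidt metric, $\mathrm{SO}(n)$ has Ricci curvature $(n-2)/4$. By the transportation inequality [OV00], a law with relative entropy $D$ with respect to Haar measure can be coupled to Haar measure so that
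$$\mathbb E\|U-U'\|_F^2\le\frac{8D}{n-2}\le\frac{16D}n .$$
Such couplings can be chosen measurably in a parameter [Vil09, Chapter 5].

Let $\mathcal G_t=(\Pi_{<t},U_{t-2},U_{t-4},\dots)$, where $\Pi_{<t}$ denotes the first $t-1$ messages. Let $I_t=I(U_t;\mathcal G_t)$, in nats. Then $I_t\le I(U_t;\Pi\mid U_{t-2},U_{t-4},\dots)$. The chain rule, applied to each parity, gives
$$\sum_tI_t\le2H(\Pi)\le2C\ln2 .$$

Using fresh randomness $\omega_t$, construct $U_t'$ from $(U_t,\mathcal G_t,\omega_t)$ so that $U_t'$ is Haar conditionally on $\mathcal G_t$ and
$$\mathbb E\|U_t-U_t'\|_F^2\le16I_t/n .$$
In particular $U_1'=U_1$. Put $y_t=U_t'\cdots U_1'b$.

Let $O_t$ be the entire input of the sender of message $t$. Put $\mathcal H_t=(\mathcal G_t,O_t,(\omega_s)_{s\ne t})$.

The inputs are independent, and partial transcripts correspond to rectangles. So $U_t$ and $O_t$ are independent given $\mathcal G_t$. It follows that $U_t'$ is Haar and independent of $\mathcal H_t$.

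On the other hand, $\mathcal H_t$ determines message $t$, every $U_s$ with $s<t$, and $U_{t+1}$. It therefore determines $y_{t-1}$ and $U_{t+1}'$. Consequently $y_t=U_t'y_{t-1}$ is uniform and independent of $\mathcal H_t$, and
$$\mathbb E\|(U_{t+1}-U_{t+1}')y_t\|^2=\frac1n\,\mathbb E\|U_{t+1}-U_{t+1}'\|_F^2\le\frac{16I_{t+1}}{n^2}.$$
Now
$$x_{t+1}-y_{t+1}=U_{t+1}(x_t-y_t)+(U_{t+1}-U_{t+1}')y_t .$$
Since $U_{t+1}$ is an isometry, summing over $t$ gives
$$\|x_{R+1}-y_{R+1}\|_{L^2}\le\frac4n\sum_t\sqrt{I_t}\le\frac{5\sqrt{(R+1)C}}n .$$
Finally, $\mathcal H_{R+1}$ contains Alice's input and the whole transcript. Take $y=y_{R+1}$. ∎

### 5.2 Embedding the function

Assume $E=E_R(f)>0$, and let $p$ be the best approximant. By Chebyshev's alternation theorem, $f-p$ takes the values $\pm E$ alternately at points $\nu_0<\dots<\nu_{R+1}$ of $\Sigma$.

Let $w$ be the probability measure on these points with $w_i\propto\prod_{j\ne i}|\nu_i-\nu_j|^{-1}$. Divided differences of order $R+1$ annihilate polynomials of degree at most $R$. So $f-p$ is orthogonal to those polynomials in $L^2(w)$, and it has norm $E$.

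Let $J$ be the matrix of multiplication by the variable, in the basis of orthonormal polynomials $p_0=1,\dots,p_{R+1}$ of $w$. Then $J$ is tridiagonal, its spectrum is $\{\nu_i\}$, and
$$f(J)_{R+1,0}=\langle f,p_{R+1}\rangle_w=\pm E .$$
Since $J\succeq0$, we can write $J=F^{\mathsf T}F$ with $F$ upper bidiagonal. This is the Cholesky factorization, or a limit of such factorizations if $J$ is singular. Put
$$Q=\operatorname{diag}(I,\ U_1,\ U_2U_1,\ \dots,\ U_{R+1}\cdots U_1),\qquad A=Q(F\otimes I_n)Q^{\mathsf T}.$$

Block row $t$ of $A$ has only the blocks $F_{tt}I$ and $F_{t,t+1}U_{t+1}^{\mathsf T}$, so the owner of $U_{t+1}$ can hold it. The last block row is public. We have $M=Q(J\otimes I_n)Q^{\mathsf T}$, whose spectrum lies in $\Sigma$. For $v=(b,0,\dots,0)$, block $R+1$ of $f(M)v$ is $\pm Ex_{R+1}$. Pad $A$ to dimension $d$ with $\sqrt{\nu_0}\,I$.

Fix the coins, and write block $R+1$ of Alice's output as $\pm Eh$, with the same sign. Let $\hat h$ be a unit vector parallel to $h$, and take $y$ from Lemma 11. Then
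$$\|h-x_{R+1}\|\ge1-Z,\qquad Z=|\langle\hat h,y\rangle|+\|x_{R+1}-y\| .$$
Since $y$ is uniform and independent of $\hat h$, we have $\mathbb E|\langle\hat h,y\rangle|\le n^{-1/2}$. Lemma 11 bounds the other term. Averaging over the coins completes the proof. ∎

## 6. Upper bounds and consequences

The upper bounds are standard. We include them to show tightness.

**Lemma 12.** Let $p$ have degree at most $R$ and satisfy $|p|\le\Lambda$ on $[0,1]$, where $R,\Lambda\ge1$. Then $p(M)v$ can be computed to error $\zeta\le1/2$ with $R$ messages of $O(d\log(R\Lambda/\zeta))$ bits each. It can also be computed with one message of $O(d^2\log(R\Lambda/\zeta))$ bits.

*Proof.* Expand $p$ in shifted Chebyshev polynomials. The coefficients have modulus at most $2\Lambda$. Run the recurrence
$$v_0=v,\qquad v_1=(2M-I)v,\qquad v_{t}=2(2M-I)v_{t-1}-v_{t-2}.$$
Message $t$ contains $v_{t-1}$ and its product with the sender's Gram matrix, each rounded to an $\eta$-net of the ball of radius $2$. The receiver then forms $v_t$.

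Chebyshev polynomials of the second kind of degree below $R$ are bounded by $R$ on $[-1,1]$. So the iterates have error $O(R^2\eta)$ and the output has error $O(R^3\Lambda\eta)$. Take $\eta$ to be a small multiple of $\zeta/(R^3\Lambda)$.

Alternatively, Bob sends $M_B$ rounded to an $\eta$-net in operator norm. The same error estimate applies. ∎

Each of the four problems is solved by a polynomial of degree $O(\mathcal K\ell)$ with $\log\Lambda=O(\ell)$. For LS, use the Chebyshev residual polynomial. For EIG, apply a Chebyshev filter to a public random vector. For PCP, shift and symmetrize a bounded approximation of the sign function [AL17], in the singular-value variable, where the gap has width $\Theta(\gamma\sqrt\lambda)$. For PCR, apply the product of the PCP and LS polynomials to a rounding of $\kappa A^{\mathsf T}y$. Lemma 12 then gives $O(d\ell\min\{d,\mathcal K\ell\})$ bits.

For LS, restarting gives the sharper bound. Maintain a common vector $x$ and privately held shares with $v-Mx=u_A+u_B$, each of norm at most $\varrho$. One step goes as follows, with all roundings accurate to $\varrho/10$.

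1. Exchange roundings $\tilde u_A$ and $\tilde u_B$ of the shares.
2. Use Lemma 12 with degree $O(\sqrt\kappa)$ to agree on $h$ with $\|\tilde u_A+\tilde u_B-Mh\|\le\varrho/10$.
3. Bob sends a rounding $g$ of $M_Bh$.

The shares for $x+h$ are $u_A+\tilde u_B-g-M_Ah$ and $u_B-\tilde u_B+g-M_Bh$. Both have norm at most $\varrho/2$. Each step costs $O(d\sqrt\kappa\log\kappa)$ bits, and $O(\log(1/\varepsilon))$ steps suffice.

**Proof of Corollary 3.**

*Part 1.* By Theorem 2, it suffices to show $E_R(f)\ge\frac18e^{-O(R/\mathcal K)}$. For LS, Chebyshev's formula for approximating a reciprocal [Ach56] gives
$$E_R(f)=\frac{\kappa-1}{2\kappa}\Big(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\Big)^R .$$

For PCP, suppose $p$ approximates the step function to error $E<1/2$ outside the gap. Then $p(1-p)$ has modulus at most $2E$ there, and it equals $1/4$ somewhere in the gap. Substituting $\sin^2(\phi/2)$ gives a trigonometric polynomial of degree at most $2R$. It is bounded by $2E$ outside a set of measure $O(1/\mathcal K)$. The trigonometric Remez inequality [BE95, §5.1] gives $1/4\le2E\,e^{O(R/\mathcal K)}$.

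*Part 2.* Stream Bob's rows before Alice's. Passing the memory state back and forth gives a protocol with $2p-1$ messages of $S$ bits each. Apply Theorem 1 and part 1.

*Part 3.* In the LS, PCP and PCR instances of Section 4.2, each *column* also involves at most one of $U$ and $V$. Give Bob the $x_2$-coordinates of every stored vector, and give Alice the rest. Linear combinations then need no communication, and each inner product costs $O(w)$ bits. Alice holds the coordinates $x_1$ and $s$, which are all she needs to recover $\xi$. Proposition 10 applies as before. ∎
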